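\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\HH}{\mathcal H^1}
\newcommand{\FF}{\mathscr F}
\newcommand{\BB}{\mathcal B}
\newcommand{\KK}{\mathcal K}
\newcommand{\II}{\mathcal I}
\newcommand{\eps}{\epsilon}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Compensated compactness without constant rank]{Compensated compactness and Hardy spaces without the constant rank condition}
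\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Coifman, Lions, Meyer, and Semmes asked in 1993 whether the weakly continuous quantities of compensated compactness theory are the same as those that belong to the Hardy space $\HH(\R^n)$. The answer is known to be positive under Murat's constant rank condition. We study arbitrary homogeneous systems with constant coefficients.

We prove that all bilinear null forms map solutions in $L^p\times L^{p'}$ into $\HH(\R^n)$ if and only if $(n-1)|1/p-1/2|\le 3/2$. For $n\le 3$ we show that Tartar's necessary conditions characterize the weakly continuous polynomials of every system, and that these polynomials are $\HH$ regular. In general the answer to the question is negative: we exhibit a weakly continuous cubic polynomial that is not $\HH$ regular.
\end{abstract}

\maketitle

\section{Introduction}
The theory of \textit{compensated compactness}, founded by F. Murat and L. Tartar \cite{Mur81,Tar79}, identifies nonlinear expressions that pass to weak limits along solutions of a linear system of partial differential equations. The standard examples are the div-curl product and the Jacobian determinant. After S. M\"uller had shown that nonnegative Jacobians are locally in $L\log L$ \cite{Mul89}, R. Coifman, P.-L. Lions, Y. Meyer, and S. Semmes found that these and many other such expressions lie in the Hardy space $\HH(\R^n)$ \cite{CLMS93}.

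Two problems from \cite{CLMS93} were taken up by S. Lindberg in \cite{Lin16}. The first asks whether the Jacobian maps onto $\HH$. It was answered negatively in \cite{Lin16} for inhomogeneous Sobolev spaces, and recently by D. Suragan \cite{Sur26} for homogeneous ones. This article concerns the second.

\begin{question}[{\cite[p. 267]{CLMS93}}]\label{Q}
Are the weakly continuous nonlinear quantities the same as those that belong to $\HH$?
\end{question}

We use the following setting. A \textit{system} on $\R^n$, $n\ge2$, is a matrix $A=A(\partial)$ of real constant-coefficient differential operators in which each row $A_i$ is homogeneous, of order $l_i$ say. It has \textit{constant rank} if $\rank A(\xi)$ is the same for all $\xi\in\R^n\setminus\{0\}$. We set $L^p_A=\{u\in L^p(\R^n,\R^m)\colon Au=0\}$. We write $u^j\wto_A u$ in $L^p_{loc}$ if, on some open set, $u^j\wto u$ in $L^p_{loc}$ and $A_iu^j\to A_iu$ in $W^{-l_i,p}_{loc}$ for all $i$. A homogeneous polynomial $F$ of degree $r\ge2$ is \textit{weakly continuous} if $u^j\wto_Au$ in $L^r_{loc}$ implies $F(u^j)\to F(u)$ in $\mathcal D'$. It is \textit{$\HH$ regular} if $\|F(u)\|_{\HH}\lesssim\|u\|_{L^r}^r$ for $u\in L^r_A$.

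For systems of constant rank, Murat determined the weakly continuous polynomials \cite{Mur81}. A. Guerra and B. Rai\c t\u a \cite{GR22} answered Question \ref{Q} positively for such systems, under the normalization that the spaces $\ker A(\xi)$ span $\R^m$; earlier cases appear in \cite{CLMS93,Lin16}.\footnote{The polynomial $\mathscr L(\nabla^2(u,v))$ proposed as a counterexample in \cite[\S6.2]{Lin16} is in fact not $\HH$ regular. If $u=x^2$ on the support of $v\in C_c^\infty(\R^3)$, its integral equals $\int(\partial_{yz}v)^2$.} The proofs rest on an $L^p$ estimate for the projection onto $\ker A$ that is equivalent to constant rank \cite{GR20}. For other systems, the known results concern quadratic forms on $L^2$ \cite{Tar79,LMZW97} and special cases, notably the system of separate convexity \cite{Mul99,LMM11}. Since $L^r_A$ may be trivial, as it is for $A=\partial_1$, the substance of Question \ref{Q} for general systems is whether weak continuity implies $\HH$ regularity.

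We begin with bilinear quantities. Given systems $A$ and $B$, a bilinear form $Q$ is a \textit{null form} if
\[Q(\lambda,\mu)=0\quad\text{whenever } A(\xi)\lambda=0\text{ and }B(\xi)\mu=0\text{ for some }\xi\ne0.\]
For first order systems, the estimate $\|Q(u,v)\|_{\HH}\lesssim\|u\|_{L^p}\|v\|_{L^{p'}}$ was proved in \cite{CLMS93} when $p=2$ and the ranks are constant. C. Li, A. McIntosh, K. Zhang, and Z. Wu \cite{LMZW97} showed that either hypothesis alone suffices. Our first result settles the case in which neither holds.

\begin{theorem}\label{ThmA}
Let $n\ge2$ and $1<p<\infty$. The following are equivalent, where {\rm(ii)--(iv)} refer to all systems $A,B$ on $\R^n$ and all their null forms $Q$.
\begin{enumerate}
\item[(i)] $\displaystyle (n-1)\left|\frac1p-\frac12\right|\le\frac32$.
\item[(ii)] $\|Q(u,v)\|_{\HH}\lesssim\|u\|_{L^p}\|v\|_{L^{p'}}$ for $(u,v)\in L^p_A\times L^{p'}_B$.
\item[(iii)] $\int_{\R^n}Q(u,v)=0$ for $(u,v)\in L^p_A\times L^{p'}_B$.
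\item[(iv)] If $(u^j,v^j)\wto(u,v)$ in $L^p_A\times L^{p'}_B$, then $Q(u^j,v^j)\to Q(u,v)$ in $\mathcal D'$.
\end{enumerate}
If the inequality in {\rm(i)} is strict, the conclusion of {\rm(iv)} holds whenever $u^j\wto_Au$ in $L^p_{loc}$ and $v^j\wto_Bv$ in $L^{p'}_{loc}$.
\end{theorem}

Thus the rank condition is superfluous for every $p$ when $n\le4$. When $n\ge5$, it is superfluous exactly for $\frac{2(n-1)}{n+2}\le p\le\frac{2(n-1)}{n-4}$.

For a polynomial $F$ of degree $r$, let $\FF$ be the symmetric $r$-linear form with $F(u)=\FF(u,\dots,u)$. Tartar \cite{Tar79} found the following necessary condition for weak continuity: for $2\le s\le r$,
\begin{equation}\label{T}
\begin{gathered}
\FF(\lambda_1,\dots,\lambda_s,\cdot,\dots,\cdot)=0\quad\text{whenever }\lambda_i\in\ker A(\xi_i)\\
\text{and }\xi_1,\dots,\xi_s\in\R^n\setminus\{0\}\text{ are linearly dependent.}
\end{gathered}
\end{equation}
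Murat's theorem says that \eqref{T} is sufficient when the rank is constant. In low dimensions we remove this hypothesis.

\begin{theorem}\label{ThmB}
Let $A$ be any system on $\R^n$, $n\le3$. A homogeneous polynomial $F$ of degree $r\ge2$ is weakly continuous if and only if it satisfies \eqref{T}. In that case $F$ is $\HH$ regular.
\end{theorem}

Condition \eqref{T} is not sufficient in any dimension $n\ge5$ (Remark \ref{RemMurat}). Finally, weak continuity itself does not imply $\HH$ regularity, or even the conclusion of M\"uller's theorem. Write the points of $\R^{13}$ as $(t,x,y)\in\R\times\R^9\times\R^3$ and let $\Box=\partial_t^2-\Delta_x$. For $u=(v^1,v^2,v^3,w^1,w^2,z^1,z^2)$ with values in $(\R^3)^7$, consider the system
\begin{equation}\label{sys}
\begin{gathered}
\curl_yv^i=0\quad(i=1,2,3),\\
\Delta_{t,x}v^i=\Box w^i,\qquad \Box v^i=\partial_t\partial_{y_1}z^i\quad(i=1,2).
\end{gathered}
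\end{equation}

\begin{theorem}\label{ThmC}
The polynomial $F(u)=\det(v^1,v^2,v^3)$ is weakly continuous for the system \eqref{sys}. However, \eqref{sys} has a compactly supported solution $u\in L^3(\R^{13})$ such that $F(u)\ge0$ on $B(0,3)$ and
\[\int_{B(0,2)}F(u)\log(2+F(u))=\infty.\]
In particular, $F(u)\notin\HH(\R^{13})$.
\end{theorem}

By the case $p=2$ of Theorem \ref{ThmA}, three is the lowest possible degree of such an example.

For the positive results we stratify the sphere of frequencies according to the ranks of the symbols. Modulo the equations, a null form vanishes on each stratum. Cutting it off to a $1/R$-neighborhood of the stratum therefore gains a factor $1/R$. The cutoff is a cone multiplier, whose $L^p$ norm can be as large as $R^{(n-1)|1/p-1/2|-1/2}$, and condition (i) says that the gain is at least the loss. Theorem \ref{ThmC} arises at the critical exponent, where the net gain is logarithmic.

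Background material is collected in \S\ref{S2}, and the multiplier estimates are proved in \S\ref{S3}. Theorems \ref{ThmA}, \ref{ThmB}, and \ref{ThmC} are proved in \S\ref{S4}, \S\ref{S5}, and \S\ref{S6}, and \S\ref{S7} lists some remaining problems.

\section{Background}\label{S2}
Throughout, $\beta=|1/p-1/2|$ and $\Sph$ is the unit sphere of $\R^n$. Implicit constants may depend on $n$, $p$, the systems, the forms, and fixed cutoff functions.

\subsection{Fourier multipliers}
We write $\|m\|_{M_p}$ for the norm of $m(D)$ on $L^p$. It depends on $p$ only through $\beta$, increases with $\beta$, and is invariant under linear changes of variables. A \textit{symbol} is a smooth, possibly matrix-valued, function on $\Sph$, extended to be homogeneous of degree $0$. Mikhlin's theorem gives $\|m\|_{M_p}\lesssim\|m\|_{C^n(\Sph)}$. For $\phi\in C_c^\infty$ the commutator $[m(D),\phi]$ is compact on $L^p$ \cite{Uch78}.

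Fix a smooth radial $\varphi$ supported in $\{1/2\le|\xi|\le2\}$ with $\sum_k\varphi(2^{-k}\xi)=1$ for $\xi\ne0$. We need the following special case of a theorem of A. Seeger.

\begin{theorem}[{\cite[Theorem 1]{See88}}]\label{Seeger}
If a symbol $m$ satisfies $\|\varphi m\|_{M_p}\le C_1$ and $\|m\|_{C^{n+1}(\Sph)}\le C_2$, then $\|m\|_{M_p}\lesssim C_1[\log(2+C_2/C_1)]^\beta$.
\end{theorem}

To systems $A$ and $B$ we attach the symbols $a(\xi)=A(\xi/|\xi|)$ and $b(\xi)=B(\xi/|\xi|)$. Then $a(D)u=0$ for $u\in L^p_A$.

\begin{lemma}\label{loc}
If $u^j\wto_A0$ in $L^p_{loc}$ and $\phi$ is a test function, then $a(D)(\phi u^j)\to0$ in $L^p(\R^n)$.
\end{lemma}

\begin{proof}
By the Leibniz rule and Rellich's theorem, $A_i(\phi u^j)\to0$ in $W^{-l_i,p}(\R^n)$ and $\phi u^j\to0$ in $W^{-1,p}(\R^n)$. The first fact controls the high frequencies and the second the low ones.
\end{proof}

\subsection{The Hardy space}
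Let $\Delta_k=\varphi(2^{-k}D)$ and $\Delta_{\le k}=\sum_{j\le k}\Delta_j$, and let $\mathcal M$ be the Hardy--Littlewood maximal operator. We use freely the Littlewood--Paley and Fefferman--Stein inequalities, and the fact that an operator on $L^p$ extends to $L^p(\ell^2)$ with the same norm \cite{Ste93}. If each $\widehat{h_k}$ is supported in an annulus $|\xi|\approx2^k$, then (see \cite[Chapter 5]{Tri83})
\begin{equation}\label{LP}
\Big\|\sum_kh_k\Big\|_{\HH}\lesssim\Big\|\Big(\sum_k|h_k|^2\Big)^{1/2}\Big\|_{L^1}\le\sum_k\|h_k\|_{L^1}.
\end{equation}
A function in $\HH$ that is nonnegative on an open set is locally in $L\log L$ there \cite[III.5.3]{Ste93}.

\subsection{Semialgebraic sets}
We refer to \cite[Chapters 2 and 9]{BCR98}. A semialgebraic set $S$ has finitely many components, each connected by piecewise analytic paths. Its frontier $\partial S=\overline S\setminus S$ has smaller dimension. Up to a set of smaller dimension, $S$ is a finite disjoint union of graphs of analytic semialgebraic maps. If $S$ is bounded and locally closed, and $g$ is continuous and semialgebraic on $S$, then \textit{\L ojasiewicz's inequality} gives
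\begin{equation}\label{Loj}
|g|\le C\dist(\cdot,\partial S)^{-N}
\end{equation}
for some $C$ and $N$, where $\dist(\cdot,\emptyset)=1$. This inequality was brought into compensated compactness in \cite{LMZW97}.

\section{Multipliers concentrated near a cone}\label{S3}
Let $n=1+k+l$ with $k\ge0$ and $l\ge1$. We use $(y,\sigma)\in\R^k\times\R^l$ as coordinates for the ray through $(1,y,\sigma)$.

\begin{definition}
A smooth map $f\colon[-4,4]^k\to\R^l$ is a \textit{model of rank $\rho$} if $\rank D^2(\theta\cdot f)\le\rho$ everywhere for all $\theta\in\R^l$, and
\[\Big\|f-\Big(\frac12\sum_{i\le\rho}\pm y_i^2,0,\dots,0\Big)\Big\|_{C^{N_1}}\le c_1.\]
Here $N_1$ is large and $c_1$ is small, depending only on $n$ and $p$.
\end{definition}

All estimates in this section are uniform over models.

\subsection{Hypersurfaces}
Let $l=1$ and $d=k+1$. Write frequencies as $(\xi,\tau)\in\R^d\times\R$, with $\xi=\xi_0(1,y)$, and put $\omega(\xi)=\xi_0f(y)$. For a smooth $\alpha(s,\xi)$ with compact support in $\R\times\{\xi_0>0,\ |y|_\infty<1\}$ and $R\ge1$, set
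\begin{equation}\label{mR}
m_R(\xi,\tau)=\int_\R e^{iRs(\tau-\omega(\xi))}\alpha(s,\xi)\,ds.
\end{equation}
For the light cone, part (ii) of the next lemma is due to Y. Heo, F. Nazarov, and A. Seeger \cite{HNS11,HNS11b}. We need it for other cones and adapt their density decomposition.

\begin{lemma}\label{cone}
Let $1<p\le2$.
\begin{enumerate}
\item[(i)] $\|m_R\|_{M_p}\lesssim R^{\rho\beta}$.
\item[(ii)] Suppose $\rho\beta>1$. Let $\mathcal R\subset[1,\infty)$ be a singleton or, if $\int\alpha(s,\xi)\,ds\equiv0$, any finite set of powers of $2$. Then
\[\Big\|\sum_{R\in\mathcal R}c_RR^{1/2-d\beta}m_R\Big\|_{M_p}\lesssim\Big(\sum_{R\in\mathcal R}|c_R|^p\Big)^{1/p}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1: the kernel.} Up to a constant, the kernel of $m_R$ is
\[K_R(x,t)=R^{-1}\int e^{i(x\cdot\xi+t\omega(\xi))}\alpha(-t/R,\xi)\,d\xi.\]
Split $\xi=(\xi',\xi'')$ with $\xi'=(\xi_1,\dots,\xi_\rho)$. For $z\in[-2,2]^\rho$, the function $\xi'\mapsto\omega(\xi)-z\cdot\xi'$ has a unique critical point, which is nondegenerate. The Hessian in $\xi''$ of the critical value is the Schur complement of $D^2_{\xi'}\omega$ in $D^2\omega$. It vanishes because $\rank D^2\omega=\rank D^2f=\rho$. By homogeneity the critical value is therefore of the form $e(z)\cdot\xi''$. Let $\Sigma=\{(z,e(z))\colon z\in[-2,2]^\rho\}$, a Lipschitz graph of dimension $\rho$. We claim that
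\begin{equation}\label{kernel}
|K_R(x,t)|\lesssim R^{-1}1_{|t|\le CR}\,(1+|t|)^{-\rho/2}(1+\dist(x,-t\Sigma))^{-N},
\end{equation}
where $N$ is as large as we wish if $N_1$ is large.

For $|t|\le1$ this is clear. For $|t|>1$ put $z=-x'/t$. If $z\notin[-2,2]^\rho$, the gradient of the phase has size $\gtrsim|x|+|t|$, and we integrate by parts. Otherwise, stationary phase in $\xi'$ turns the integral into
\[|t|^{-\rho/2}\int e^{i(x''+te(z))\cdot\xi''}\tilde\alpha(\xi'')\,d\xi'',\]
where $\tilde\alpha$ has uniformly bounded support and derivatives, and we integrate by parts in $\xi''$. This proves \eqref{kernel}. Hence $\|K_R\|_{L^1}\lesssim R^{\rho/2}$, and interpolation with $L^2$ gives (i).

\textit{Step 2: the density decomposition.} Now let $\rho\beta>1$, so that $\rho>2$. Fix $R$, a set $E\subset\R^{d+1}$ of finite measure, and $g$ with $|g|\le1_E$. Let
\[\delta(z)=\sup_{1\le r\le R}r^{-1}|E\cap B(z,r)|.\]
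Put $E_1=E\cap\{\delta\le2\}$ and $E_\lambda=E\cap\{\lambda<\delta\le2\lambda\}$ for $\lambda=2,4,8,\dots$, and let $g_\lambda=g1_{E_\lambda}$.

Choose a function $h(s)\approx(1+|s|)^{-2}$ with compactly supported Fourier transform. Choose a cutoff $\alpha_0(\xi)\ge0$ that equals $1$ on the support of $\alpha$ and is compactly supported in $\{\xi_0>0,\ |y|_\infty<1\}$. Set $\mu_R=\alpha_0(\xi)h(R(\tau-\omega(\xi)))$, so that $|m_R|^2\lesssim\mu_R$. We show that
\begin{equation}\label{L2}
\int\mu_R|\widehat{g_\lambda}|^2\lesssim R^{-1}\lambda^{2/\rho}|E|.
\end{equation}
Step 1 used no smoothness in $s$, so the kernel $H$ of $\mu_R$ obeys \eqref{kernel}. In particular,
\[|H(z)|\lesssim R^{-1}(1+|z|)^{-\rho/2}(1+|z|/R)^{-d-1}.\]
Split $H$ smoothly at radius $r=\lambda^{2/\rho}$. Since $\sup_\xi\int\mu_R\,d\tau\lesssim1/R$, the inner part has Fourier transform $O(r/R)$, and it contributes $O(r|E|/R)$ to $\langle H*g_\lambda,g_\lambda\rangle$. For $z\in E_\lambda$ and $s\ge1$ we have $|E_\lambda\cap B(z,s)|\lesssim\lambda s(1+s/R)^d$; for $s>R$ this follows by covering with balls of radius $R/2$. Summing over dyadic $s\ge r$, the outer part contributes $O(\lambda r^{1-\rho/2}|E|/R)$. This proves \eqref{L2}.

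Next we show, for any fixed $0<\gamma\le1/d$, that
\begin{equation}\label{L1}
\|K_R*g_\lambda\|_{L^1}\lesssim R^{(d-1)/2}\lambda^{1/\rho-(1-\gamma)/2}|E|.
\end{equation}
For $\lambda=1$ this follows from Step 1, as $\rho\le d-1$. Let $\lambda\ge2$ and $E_\lambda\neq\emptyset$; then $\lambda\lesssim R^d$, so $\lambda^\gamma\lesssim R$. Vitali's lemma covers $E_\lambda$ by balls $B(z_i,5r_i)$ with $1\le r_i\le R$ and $\sum r_i\le|E|/\lambda$. The cone $\Gamma=\{(-t\varsigma,t)\colon\varsigma\in\Sigma,\ |t|\le CR\}$ has dimension $\rho+1\le d$, so its $s$-neighborhood has measure $O(R^ds)$ for $s\lesssim R$. Let $\Omega$ be the union of the $(5r_i+\lambda^\gamma)$-neighborhoods of the sets $z_i+\Gamma$. Then $|\Omega|\lesssim R^d\lambda^{\gamma-1}|E|$. On $\Omega$, \eqref{L1} follows from the Cauchy--Schwarz inequality and \eqref{L2}. By \eqref{kernel}, the integral over the complement of $\Omega$ is $O(R^{\rho/2}\lambda^{-\gamma(N-d-1)}|E|)$, which is acceptable for large $N$.

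\textit{Step 3: summation.} Give $\mathcal R\times\R^{d+1}$ the measure $\nu$ that equals $R^d\,dz$ on $\{R\}\times\R^{d+1}$, and let
\[Ug=\sum_{R\in\mathcal R}R^{(d+1)/2}K_R*g(R,\cdot).\]
We have $\sum_{R\in\mathcal R}|m_R|^2/\mu_R\lesssim1$. Indeed, if $\alpha$ has mean zero in $s$, then $|m_R|^2/\mu_R\lesssim\min(s^2,s^{-2})$ with $s=R|\tau-\omega(\xi)|$.

Let $|g|\le1_{\mathcal E}$, and decompose each $g(R,\cdot)$ as in Step 2. Then \eqref{L2}, with the Cauchy--Schwarz inequality in $R$, and \eqref{L1} give
\[\|Ug_\lambda\|_{L^2}\lesssim\lambda^{1/\rho}\nu(\mathcal E)^{1/2},\qquad\|Ug_\lambda\|_{L^1}\lesssim\lambda^{1/\rho-(1-\gamma)/2}\nu(\mathcal E).\]
By H\"older's inequality, $\|Ug_\lambda\|_{L^p}\lesssim\lambda^{1/\rho-(1-\gamma)\beta}\nu(\mathcal E)^{1/p}$. For small $\gamma$ this is summable in $\lambda$, both for $p$ and for all nearby exponents. Thus $U$ is of restricted type at these exponents, and real interpolation shows that $U\colon L^p(\nu)\to L^p$ is bounded. Applying $U$ to $g(R,\cdot)=c_RR^{-d/p}w$, $w\in L^p$, gives (ii).
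\end{proof}

\subsection{Cutoff functions}\label{cutoffs}
Let $f$ be a model with any $l\ge1$. Put $q=\sigma-f(y)$ and $\BB_r=\{|y|_\infty<r,\ |q|_\infty<r\}$. Fix $\vartheta(y,q)\in C_c^\infty(\BB_1)$ equal to $1$ on $\BB_{1/2}$, and a large integer $J=J(n)$. Choose $\kappa\in C_c^\infty(\R^l)$ supported in $\{1<t_1<2,\ |(t_2,\dots,t_l)|<1\}$, with integral $1$ and vanishing moments of orders $1,\dots,J$. Set
\[\chi(q)=\int e^{it\cdot q}\kappa(t)\,dt,\qquad\text{so that}\qquad1-\chi(q)=O(|q|^{J+1}).\]
The support of $\kappa$ is chosen so that only directions $t$ in which $D^2(t\cdot f)$ has maximal rank occur.

\begin{lemma}\label{cut}
Let $R\ge2$ and $1\le j\le l$.
\begin{enumerate}
\item[(i)] $\|\vartheta\chi(Rq)\|_{M_p}+R\|\vartheta q_j\chi(Rq)\|_{M_p}\lesssim R^{k\beta}\log R$.
\item[(ii)] If $(k+1)\beta\le3/2$, then $\|\varphi\vartheta q_j\chi(Rq)\|_{M_p}\lesssim1$.
\item[(iii)] If $(k+1)\beta<3/2$, then $\|\vartheta q_j\chi(Rq)\|_{M_p}\lesssim R^{-c}$ for some $c>0$.
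\item[(iv)] If $l=1$ and $k=\rho=8$, then $\big\|\frac1L\sum_{i=1}^L\vartheta q\chi(2^iq)\big\|_{M_3}\lesssim L^{-1/6}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $\chi(Rq)$ and $Rq_j\chi(Rq)$ have the form $\int e^{iRt\cdot q}\tilde\kappa(t)\,dt$, with $\tilde\kappa=\kappa$ or $i\partial_j\kappa$. Write the frequency as $(\xi,\tau)\in\R^{k+1}\times\R^l$ and substitute $t=s\xi_0\theta$, where $\theta=(1,\theta')$. The integral becomes
\[\int_{|\theta'|<1}\int_\R e^{iRs(\theta\cdot\tau-\xi_0\,\theta\cdot f(y))}\,\tilde\kappa(s\xi_0\theta)\,\xi_0^ls^{l-1}\,ds\,d\theta'.\]
Each $\theta\cdot f$ is a scalar model of rank $\rho$, with $2c_1$ in place of $c_1$. On the support of $\varphi\vartheta$ the inner integral therefore agrees with a multiplier \eqref{mR} in the variables $(\xi,\theta\cdot\tau)$. By Lemma \ref{cone}, its norm is $O(R^{\rho\beta})$, and it is $O(R^{(k+1)\beta-1/2})$ if $\rho\beta>1$.

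This gives (ii), and with Theorem \ref{Seeger} it gives (i). For (iii), use the first bound if $\rho\beta<1$. Otherwise increase $\beta$ slightly and use the second. Then apply Theorem \ref{Seeger}.

In (iv) we have $\beta=1/6$, $\rho\beta>1$ and $d\beta-1/2=1$, and the amplitude has mean zero in $s$. Lemma \ref{cone}(ii), with $p=3/2$ and $c_R=1/L$, gives the bound $C_1\approx L^{-1/3}$ in Theorem \ref{Seeger}. We may take $C_2\approx2^{11L}$, which costs a factor $L^{1/6}$.
\end{proof}

The next lemma will take care of the endpoints in Theorem \ref{ThmA}.

\begin{lemma}\label{Jordan}
Let $l=1$, $(n-1)\beta\le3/2$, $w\in L^p(\R^n)$ and $j\ge1$. If $(\psi q^j)(D)w=0$ for all symbols $\psi$ supported in $\BB_{1/2}$, then $(\psi q)(D)w=0$ for all such $\psi$.
\end{lemma}

\begin{proof}
It suffices to lower $j$ by one when $j\ge2$. Since $1-\chi(Rq)$ is a smooth multiple of $q$,
\[\Delta_i(\psi q^{j-1})(D)w=(\psi q^{j-2})(D)\,U_Rw,\qquad U_R=\Delta_i(\vartheta q\chi(Rq))(D).\]
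The operators $U_R$ are uniformly bounded on $L^p$ by Lemma \ref{cut}(ii), and their norms on $L^2$ are $O(1/R)$. Hence $U_Rw\wto0$ as $R\to\infty$, and the left side vanishes for every $i$.
\end{proof}

\section{Proof of Theorem \ref{ThmA}}\label{S4}
In \S\ref{strat} and \S\ref{division} we divide a null form by the symbols $a$ and $b$, up to an error that is small in $M_p$. We deduce the positive statements in \S\ref{positive} and prove sharpness in \S\ref{sharp}.

The objects below depend on a parameter $\eps\in(0,1/2)$. A quantity is \textit{moderate} if it is at most $\eps^{-N}$ for some $N$ independent of $\eps$. A smooth function is moderate if each of its $C^j$ norms is. It \textit{avoids} a set $Z$ if, for some $N$, it vanishes on the $\eps^N$-neighborhood of $Z$. When many charts are in use, the exponents are understood to be the same for all of them.

\subsection{A stratification of the sphere}\label{strat}

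\begin{lemma}\label{strata}
There is a finite partition of $\Sph$ into semialgebraic \textit{strata}, invariant under $\xi\mapsto-\xi$, such that each stratum $S$, of dimension $k$ say, has the following properties.
\begin{enumerate}
\item[(i)] $\partial S$ is covered by strata of smaller dimension.
\item[(ii)] After a rotation, $S$ is the graph $\sigma=G(y)$ of an analytic map on a connected open subset of $\R^k$. The ranks of $a$ and $b$ are constant on $S$.
\item[(iii)] If $k\le n-2$, there is $\rho$ such that $\rank D^2(\theta\cdot G)\le\rho=\rank D^2G_1$ everywhere, for all $\theta$.
\item[(iv)] If $k=n-2$, there is a polynomial $P(y,\sigma)$ with $P=0$ and $\partial_\sigma P\ne0$ on $S$. There are also rational matrices $U_A,W_A$, regular and invertible on $S$, such that $U_AA(1,y,\sigma)W_A$ has the columns $P^{a_j}e_j$. Here $a_j\in\{0,1,\dots,\infty\}$, and $a_j=\infty$ stands for a zero column. The same holds for $B$, with matrices $U_B,W_B$ and exponents $b_i$.
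\end{enumerate}
\end{lemma}

\begin{proof}
We descend in dimension, starting from $\Sph$. A symmetric closed semialgebraic set of dimension $k$ is, up to a set of smaller dimension, a finite disjoint union of antipodal pairs of connected analytic graphs. On each graph, rotate $\sigma$ so that the maximum of $\rank D^2(\theta\cdot G)(y)$ over all $\theta$ and $y$ is attained with $\theta=e_1$. By analyticity, the ranks of $a$, $b$ and $D^2G_1$ are maximal outside a semialgebraic subset of smaller dimension.

If $k=n-2$, the polynomials vanishing on the graph form a prime ideal of height one, generated by some $P$. Since the graph projects onto an open set, $\partial_\sigma P$ is a nonzero polynomial, and it is not divisible by $P$. The localization $\R[y,\sigma]_{(P)}$ is a discrete valuation ring. The Smith normal form over this ring gives (iv) outside a subset of smaller dimension.

The closure of all the exceptional sets and frontiers, together with its antipode, is the set to be treated next. The components of what remains are the strata of dimension $k$.
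\end{proof}

For $y$ parametrizing a point of $S$, let $a^+(y)$ and $b^+(y)$ be the Moore--Penrose inverses of $a$ and $b$ at that point. They are analytic and semialgebraic by (ii).

\begin{lemma}\label{charts}
Let $S$ be a stratum of dimension $k\le n-2$, let $N$ be given, and let $\zeta\in S$ satisfy $\dist(\zeta,\partial S)\ge\eps^N$. There is a linear change of coordinates in $\R^n$, moderate together with its inverse, after which $\zeta$ is the point $(y,\sigma)=0$ and $S\cap\BB_4=\{q=0\}\cap\BB_4$ for a model $f$. The box $\BB_4$ has diameter at most $\eps^N$ in the original sphere, and $f$, $a^+$, $b^+$ are moderate. If $k=n-2$, the matrices in Lemma \ref{strata}{\rm(iv)}, the function $P/q$, and their inverses are smooth and moderate on $\BB_4$.
\end{lemma}

\begin{proof}
Let $\zeta=(y_0,G(y_0))$. By \eqref{Loj}, $|y_0|$ and the reciprocal of the least nonzero singular value of $D^2G_1(y_0)$ are moderate. For the same reason $G$, $a^+$, $b^+$ and, if $k=n-2$, the rational functions in question and $1/\partial_\sigma P$ are defined and moderate on a ball of radius $\eps^{N'}$. Choose a matrix $L$, moderate with its inverse, such that $L^TD^2G_1(y_0)L=\operatorname{diag}(\pm1,\dots,\pm1,0,\dots,0)$. Substitute
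\[y=y_0+rL\tilde y,\qquad\sigma=G(y_0)+rDG(y_0)L\tilde y+(r^2\tilde\sigma_1,r\tilde\sigma_2,\dots,r\tilde\sigma_l).\]
This affine map is induced by a linear map of $\R^n$. By Taylor's formula, the new graph differs from the quadratic normal form in $C^{N_1}$ by at most $r$ times a moderate quantity. It remains to take for $r$ a high power of $\eps$.
\end{proof}

We call such coordinates a \textit{chart}. For $k=n-1$ a chart is just a small rescaled cube in $S$, and there are no variables $q$.

\subsection{Approximate division}\label{division}
The next lemma is a quantitative form of Ditkin's condition from the theory of spectral synthesis.

\begin{lemma}\label{Ditkin}
Consider a chart with $k\le n-2$ and $(k+1)\beta<3/2$. Let $T$ be a moderate symbol supported in $\BB_{1/2}$ and vanishing on $\{q=0\}$. For every $N$ there is a moderate scalar function $h(q)$ such that $\|hT\|_{M_p}\le\eps^N$ and $(1-h)T$ avoids $S$.
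\end{lemma}

\begin{proof}
Write $T=\sum_j\vartheta q_jT_j$ with moderate symbols $T_j$. By Lemma \ref{cut}(iii), we have $\|\chi(Rq)T\|_{M_p}\le\eps^N/2$ when $R$ is a suitable power of $1/\eps$. The symbol $\tilde T=(1-\chi(Rq))T$ is moderate, and its derivatives of order at most $J$ vanish on $\{q=0\}$. If $\vartheta_0\in C_c^\infty(\R^l)$ equals $1$ near $0$, then, in the chart, $\|\vartheta_0(R'q)\tilde T\|_{C^J}\lesssim\|\tilde T\|_{C^{J+1}}/R'$. By Mikhlin's theorem we may take
\[h=\chi(Rq)+(1-\chi(Rq))\vartheta_0(R'q),\]
with $R'$ a higher power of $1/\eps$.
\end{proof}

We identify $Q$ with a matrix, so that $Q(\lambda,\mu)=\mu\cdot Q\lambda$.

\begin{prop}\label{div}
Let $(n-1)\beta\le3/2$, and let $Q$ be a null form. Then $Q=E+X+Y$, where $E,X,Y$ are moderate symbols, $\|E\|_{M_p}\le\eps$, and
\begin{equation}\label{XY}
X(D)u=0\quad\text{for }u\in L^p_A,\qquad Y^T(D)v=0\quad\text{for }v\in L^{p'}_B.
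\end{equation}
If $(n-1)\beta<3/2$, we may take $X=X'a$ and $Y=b^TY'$ with $X',Y'$ moderate.
\end{prop}

\begin{proof}
Let $\II$ be the class of sums $X+Y$ of the asserted kind. Let $\KK$ be the class of symbols $T$ such that $\mu\cdot T(\xi)\lambda=0$ for all $\xi\in\Sph$, $\lambda\in\ker a(\xi)$ and $\mu\in\ker b(\xi)$. Call $Z\subset\Sph$ \textit{removable} if, for every moderate $T\in\KK$ and every $N$, there is a decomposition into moderate terms
\[T=E+I+T',\qquad\|E\|_{M_p}\le\eps^N,\quad I\in\II,\quad T'\in\KK,\]
in which $T'$ avoids $Z$ and is supported within distance $\eps^N$ of $\supp T$. A finite union of removable sets is removable, because the support condition lets us remove them in turn with increasing values of $N$. Since $Q\in\KK$, it suffices to show that $\Sph$ is removable. We prove by induction on the dimension $k$ that each stratum $S$ is removable.

By the induction hypothesis we may assume that $T$ avoids $\partial S$. Lemma \ref{charts} then provides arbitrarily small charts at all points of $S$ near $\supp T$. Each box $\BB_{1/2}$ contains a ball of radius $\eps^{N'}$ about its center. Hence there is a moderate number of moderate functions $\psi_\nu$, each supported in one such box, for which $(1-\sum\psi_\nu)T$ avoids $S$. As $N$ is arbitrary, we may treat the terms $\psi_\nu T$ separately. So assume that $T$ is supported in the box $\BB_{1/2}$ of one chart.

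\textit{Case 1: $k\ne n-2$ or $(n-1)\beta<3/2$.} Put
\[T_1=(\Id-b^+b)^T\,T\,(\Id-a^+a),\]
where $a^+,b^+$ depend on $y$ only and $a,b$ depend on $(y,q)$. Then
\[T-T_1=Ta^+a+b^T(b^+)^TT(\Id-a^+a)\in\II,\]
and $T_1\in\KK$. On $\{q=0\}$ the matrices $\Id-a^+a$ and $\Id-b^+b$ project onto $\ker a$ and $\ker b$, so $T_1$ vanishes there. If $k=n-1$, this means that $T_1=0$. Otherwise $(k+1)\beta<3/2$, and we take $E=hT_1$ and $T'=(1-h)T_1$, with $h$ from Lemma \ref{Ditkin}.

\textit{Case 2: $k=n-2$ and $(n-1)\beta=3/2$.} We show that $T\in\II$. Let $w_j$ and $w_i'$ be the rows of $W_A^{-1}$ and $W_B^{-1}$, and let $t_{ij}$ be the entries of $W_B^TTW_A$. Then
\[T=\sum_{i,j}t_{ij}(w_i')^Tw_j.\]
If $a_j<\infty$, then $P^{a_j}w_j$ is a smooth combination of the rows of $a$. Thus $(\psi q^{a_j}w_j)(D)u=0$ for $u\in L^p_A$ and all $\psi$ supported in $\BB_{1/2}$. So the terms with $a_j=0$ can be put into $X$, and likewise the terms with $b_i=0$ into $Y$.

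Suppose $a_j,b_i\ge1$. On $S$, the corresponding columns of $W_A$ and $W_B$ lie in $\ker a$ and $\ker b$. Hence $t_{ij}$ vanishes on $S$ and is a smooth multiple of $q$. If $a_j<\infty$, Lemma \ref{Jordan} applied to $(\vartheta w_j)(D)u$ shows that the term can be put into $X$. If $b_i<\infty$, it can be put into $Y$. If $a_j=b_i=\infty$, the two columns lie in the kernels throughout the chart, so $t_{ij}=0$.
\end{proof}

\subsection{Consequences of condition (i)}\label{positive}
The space $L^{p'}_B$ is invariant under $x\mapsto-x$. Therefore \eqref{XY} gives $\int v\cdot Y(D)w=0$, that is,
\begin{equation}\label{basic}
\int Q(w,v)=\int v\cdot E(D)w+\int v\cdot X(D)w\qquad\text{for }w\in L^p,\ v\in L^{p'}_B.
\end{equation}

\begin{proof}[Proof of {\rm(i)} $\Rightarrow$ {\rm(ii)}]
Let $u\in L^p_A$ and $v\in L^{p'}_B$ have norm one. By \eqref{LP},
\[\Big\|\sum_kQ(\Delta_ku,\Delta_{\le k-5}v)\Big\|_{\HH}\lesssim\|(\Delta_ku)\|_{L^p(\ell^2)}\|\mathcal Mv\|_{L^{p'}}\lesssim1,\]
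and the other paraproduct is treated in the same way. What remains of $Q(u,v)$ consists of the sums $h=\sum_kh_k$ with $h_k=Q(\Delta_ku,\Delta_{k+c}v)$ and $|c|\le4$. Here $\sum_k\|h_k\|_{L^1}\lesssim1$, and \eqref{LP} gives
\[\|h\|_{\HH}\lesssim\sum_j\|\Delta_jh\|_{L^1}\lesssim1+\sum_{i\ge5}I_i,\qquad I_i=\sum_k\|\Delta_{k-i}h_k\|_{L^1}.\]
Fix $i\ge5$ and put $g_k=\Delta_{k-i}\operatorname{sgn}(\Delta_{k-i}h_k)$. Then $I_i=\sum_k\int Q(g_k\Delta_ku,\Delta_{k+c}v)$, with $|g_k|\lesssim1$ and $|\nabla g_k|\lesssim2^{k-i}$. The spectrum of $g_k\Delta_ku$ lies in an annulus $|\xi|\approx2^k$. Let $X_k$ be $X$ cut off smoothly to a slightly larger annulus. Since $X_k(D)\Delta_ku=0$, the decay of the kernel of $X_k$ gives
\begin{equation}\label{comm}
|X(D)(g_k\Delta_ku)|=|[X_k(D),g_k]\Delta_ku|\lesssim2^{-i}\|X\|_{C^{n+2}}\,\mathcal M\Delta_ku.
\end{equation}
Apply \eqref{basic} to each term, and then H\"older's inequality in $L^p(\ell^2)\times L^{p'}(\ell^2)$. This yields $I_i\lesssim\eps+2^{-i}\eps^{-N}$ for all $\eps\in(0,1/2)$. Hence $I_i\lesssim2^{-i/(N+1)}$, which is summable.
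\end{proof}

\begin{proof}[Proof of {\rm(i)} $\Rightarrow$ {\rm(iv)} and of the last assertion]
By bilinearity we may assume that $u=v=0$. Let $\phi$ be a test function, and apply \eqref{basic} to $\phi u^j$ and $v^j$. The first term is $O(\eps)$. The second tends to zero because $X(D)(\phi u^j)=[X(D),\phi]u^j$ and the commutator is compact. This proves (iv).

For the last assertion, replace $v^j$ by $\phi_0v^j$, where $\phi_0$ is a test function equal to $1$ on $\supp\phi$. Use $Q=E+X'a+b^TY'$. The first term again contributes $O(\eps)$, and the other two tend to zero by Lemma \ref{loc}.
\end{proof}

\subsection{Sharpness}\label{sharp}
Clearly (ii) implies (iii). Condition (iv) also implies (iii): the sequences $j^{n/p}u(j\cdot)$ and $j^{n/p'}v(j\cdot)$ tend weakly to zero, while $Q$ of them tends to $(\int Q(u,v))\delta_0$. The following example completes the proof of Theorem \ref{ThmA}. It is a conic analogue of L. Schwartz's counterexample to spectral synthesis \cite{Sch48}.

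\begin{proof}[Proof of {\rm(iii)} $\Rightarrow$ {\rm(i)}]
Let $d=n-1$ and suppose that $d\beta>3/2$. By symmetry we may take $p>2$. On $\R\times\R^d$ let $\Phi_0=\cos(t|D_x|)\phi$, where $\phi\ne0$ is real and $\hat\phi\in C_c^\infty(\R^d\setminus\{0\})$. Conservation of energy and the dispersive estimate for the wave equation give
\begin{equation}\label{disp}
\|\partial^\gamma\Phi_0(t,\cdot)\|_{L^p}\lesssim_\gamma(1+|t|)^{-(d-1)\beta}.
\end{equation}
The inequality $d\beta>3/2$ is equivalent to $(d-1)\beta-1>1/p$. Hence the space-time gradients $U=(U_0,U')=\nabla\Phi_0$ and $W=(W_0,W')=\nabla(t\partial_t\Phi_0)$ belong to $L^p(\R^n)$. They solve the first order system
\[\curl U=\curl W=0,\qquad\partial_tU_0-\dive_xU'=0,\qquad\partial_tW_0-\dive_xW'=2\partial_tU_0,\]
which we take as $A$.

An element of $\ker A(\zeta)$, with $\zeta=(\tau,\xi)\ne0$, has the form $(s\zeta,s'\zeta)$, where $s(\tau^2-|\xi|^2)=0$ and $s'(\tau^2-|\xi|^2)=2s\tau^2$. These equations force $s=0$. Thus $Q((U,W),v)=U_0v$ is a null form for $A$ and $B=0$. But $U_0=\partial_t\Phi_0\ne0$, so $\int U_0v\neq0$ for some $v\in L^{p'}$.
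\end{proof}

\begin{remark}\label{RemMurat}
Let $n\ge5$, and let $r>2(n-1)/(n-4)$ be even. For the system above, $F=U_0^r$ satisfies \eqref{T}. It is not weakly continuous, because along the solutions $j^{n/r}(U,W)(j\cdot)$ it converges to a positive multiple of $\delta_0$. So Murat's theorem fails without the rank condition.
\end{remark}

\section{Proof of Theorem \ref{ThmB}}\label{S5}
The main case is $n=r=3$. In \S\ref{S51} and \S\ref{S52} we take $n=3$ and repeat the argument of \S\ref{division} on the product $\Sph\times\Sph\times\Sph$, whose points we denote by $\omega=(\omega_1,\omega_2,\omega_3)$. The new ingredient is division by $\det\omega$.

\subsection{Division by the determinant}\label{S51}
Take the strata of Lemma \ref{strata} with $B=0$. A \textit{cell} is a product $S=S_1\times S_2\times S_3$ in which each factor is a stratum or a point. The frontier of a cell is covered by finitely many cells of smaller dimension. We use the graph coordinates $y_i$ on $S_i$.

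\begin{lemma}\label{detdiv}
For every cell $S$ there is a finite union $S'\supset\partial S$ of cells of smaller dimension with the following property. If a moderate function $g$ on $S$ avoids $S'$ and vanishes where $\det\omega=0$, then $g=g'\det\omega$ with $g'$ moderate and $\supp g'\subset\supp g$.
\end{lemma}

\begin{proof}
We may assume that $\det\omega$ does not vanish identically on $S$. Let $\gamma_i(y_i)$ be the vector $(1,y_i,G(y_i))$ representing $\omega_i$, rotated back to the original coordinates. By \eqref{Loj} it suffices to divide by $\mathsf D=\det(\gamma_1,\gamma_2,\gamma_3)$.

If $S_i$ is a point, put the sets $\{\omega_j=\pm\omega_i\}$, $j\neq i$, into $S'$. After replacing some factors by their antipodes, we may then assume that $\omega_i\parallel\omega_j$ occurs off $S'$ only when $S_i=S_j$ and $y_i=y_j$.

Suppose first that all three factors are the same open stratum. Then $\mathsf D=\pm(y_2-y_1)\wedge(y_3-y_1)$ is a quadratic form of signature $(2,2)$ in $z=(y_2-y_1,y_3-y_1)$. Expand $g$ in a Taylor polynomial in $z$, with $y_1$ as a parameter and with remainder $O(|z|^j)$. Each homogeneous term vanishes on the cone $\mathsf D=0$ and is therefore divisible by $\mathsf D$. The cone is smooth away from $0$. So on each shell $|z|\approx s\le1$ the remainder is divisible by $\mathsf D$, and by scaling the quotient has derivatives of order $i\le j-3$ of size $O(s^{j-2-i}\|g\|_{C^{2j}})$. As $j$ is arbitrary, $g/\mathsf D$ is smooth and moderate.

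In all other cases write
\[\mathsf D=\mathsf G\prod(y_i-y_j),\]
the product being over those $i<j$ for which $S_i=S_j$ is a curve. Then $\mathsf G$ is analytic and semialgebraic. We claim that $S'$ can be enlarged so that $\nabla\mathsf G\ne0$ at every zero of $\mathsf G$ off $S'$, and so that off $S'$ the zero set of $\mathsf G$ meets these diagonals $y_i=y_j$ transversally. Given the claim, divide $g$ successively by the factors $y_i-y_j$. By continuity the quotient still vanishes on $\{\mathsf G=0\}$, and we divide it by $\mathsf G$. The result is moderate, by \eqref{Loj} applied to $(|\mathsf G|+|\nabla\mathsf G|)^{-1}$ on $S\setminus\overline{S'}$.

To prove the claim, suppose first that some factor is open. We may label the factors so that $S_3$ is open and $S_1,S_2$ are not the same open stratum. Then $\mathsf G=\nu(y_1,y_2)\cdot\gamma_3$, where $\nu$ is $\gamma_1\times\gamma_2$ or $\gamma_1\times\gamma_2/(y_1-y_2)$ and does not vanish off $S'$. Hence $\nabla_{y_3}\mathsf G\ne0$ at the zeros of $\mathsf G$.

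Now let all factors be points or curves. By Lemma \ref{strata}(iii), each curve either lies in a great circle or has $\det(\gamma,\gamma',\gamma'')\ne0$ everywhere. If $S_1=S_2$ is an arc of a great circle, then $\mathsf G$ depends only on $\omega_3$ and has finitely many zeros in $S_3$, so we put $\{\mathsf G=0\}$ into $S'$. We may therefore assume that any repeated curve has nonzero curvature. There are three kinds of points to examine.

If $\omega_1=\omega_2=\omega_3$, then $\mathsf G=\pm\frac12\det(\gamma,\gamma',\gamma'')\ne0$.

If $\omega_1=\omega_2\ne\omega_3$, then along the diagonal $y_1=y_2$ the function $\mathsf G$ is locally a nonvanishing multiple of $\det(\gamma,\gamma',\gamma_3)$. The derivative of the latter along the diagonal is $\det(\gamma,\gamma'',\gamma_3)$. The two vanish together only if $\gamma_3\parallel\gamma$, which is excluded.

Finally, let $Z$ be the semialgebraic set where $\mathsf G=0$, $\nabla\mathsf G=0$ and no two $\omega_i$ are parallel. At a point of $Z$ the $\omega_i$ lie on a unique great circle, with unit normal $\nu$. For each curve $S_i$, the equation $\partial_{y_i}\mathsf D=0$ says that $\nu\cdot\gamma_i'=0$. Along any smooth path in $Z$ we thus have $\nu\cdot\omega_i=\nu\cdot\dot\omega_i=0$, and hence $\dot\nu\cdot\omega_i=0$ for all $i$. Since also $\dot\nu\cdot\nu=0$, we get $\dot\nu=0$. So only finitely many great circles occur. As $\mathsf D\not\equiv0$, each of them fails to contain some curve $S_i$, and it meets that curve in a finite set. Therefore $Z$ is covered by finitely many cells of smaller dimension, which we put into $S'$.
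\end{proof}

\subsection{Trilinear forms}\label{S52}
For a smooth function $E(\omega)$, let $\|E\|_*$ be the infimum of $\sum_\nu\prod_{i=1}^3\|e_{\nu i}\|_{M_3}$ over all expansions $E=\sum_\nu\prod_ie_{\nu i}(\omega_i)$ into symbols. This norm is submultiplicative. Expansion in spherical harmonics shows that $\|E\|_*\lesssim\|E\|_{C^J}$, provided the integer $J$ of \S\ref{cutoffs} is large. Define
\[\Lambda_E(w_1,w_2,w_3)=\sum_\nu\int_{\R^3}\prod_ie_{\nu i}(D)w_i,\qquad w_i\in L^3.\]
For Schwartz functions, this is a constant times the integral of $E\,\hat w_1\hat w_2\hat w_3$ over $\xi_1+\xi_2+\xi_3=0$. So $\Lambda_E$ does not depend on the expansion, and $\Lambda_E=0$ when $E$ is a multiple of $\det\omega$. We extend this notation componentwise to functions whose values are trilinear forms.

\begin{prop}\label{tridiv}
Let $\FF$ be a trilinear form with $\FF(\lambda_1,\lambda_2,\lambda_3)=0$ whenever $\lambda_i\in\ker a(\omega_i)$ and $\det\omega=0$. There are moderate $E,X_1,X_2,X_3$, with $\|E\|_*\le\eps$, such that for all $w_i\in L^3$,
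\begin{equation}\label{tri}
\begin{aligned}
\int\FF(w_1,w_2,w_3)={}&\Lambda_E(w_1,w_2,w_3)+\Lambda_{X_1}(a(D)w_1,w_2,w_3)\\
&+\Lambda_{X_2}(w_1,a(D)w_2,w_3)+\Lambda_{X_3}(w_1,w_2,a(D)w_3).
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
Let $\KK$ now be the class of smooth form-valued $T(\omega)$ that satisfy the hypothesis on $\FF$ at each $\omega$. Let $\II\subset\KK$ consist of the sums
\[X_1(a(\omega_1)\cdot,\cdot,\cdot)+X_2(\cdot,a(\omega_2)\cdot,\cdot)+X_3(\cdot,\cdot,a(\omega_3)\cdot)+Y\det\omega\]
with moderate $X_i$ and $Y$. Define removable sets as in the proof of Proposition \ref{div}, with $\|\cdot\|_*$ in place of the $M_p$ norm. It suffices to show, by induction on the dimension, that every cell $S$ is removable.

We may assume that $T\in\KK$ avoids the set $S'$ of Lemma \ref{detdiv}. As before, we may also assume that $T$ is supported in a product of three boxes $\BB_{1/2}$. (A factor that is a point has charts with $k=0$.) Let $q=(q^1,q^2,q^3)$ collect the normal variables. Put $\pi_i=\Id-a^+(y_i)a(\omega_i)$ and $T_1=T(\pi_1\cdot,\pi_2\cdot,\pi_3\cdot)$. Then $T-T_1\in\II$, and $T_1$ vanishes where $q=0$ and $\det\omega=0$. By Lemma \ref{detdiv}, $T_1=Y\det\omega$ on $\{q=0\}$ for some moderate $Y$, which we extend by means of a cutoff in $q$. Thus $T_2=T_1-Y\det\omega$ belongs to $\KK$ and vanishes on $\{q=0\}$.

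If all factors are open, then $T_2=0$. Otherwise, repeat the proof of Lemma \ref{Ditkin} with $\prod_i\chi(Rq^i)$ in place of $\chi(Rq)$, the product being over the factors that are not open. These have $k\le1$, and $\beta=1/6$. So Lemma \ref{cut}(i) bounds $\|T_2\prod_i\chi(Rq^i)\|_*$ by a moderate multiple of $R^{-1+3/6}\log^3R$. We obtain a moderate scalar $h$ such that $\|hT_2\|_*\le\eps^N$ and $(1-h)T_2\in\KK$ avoids $S$.
\end{proof}

\subsection{Completion of the proof}
Let $n\le3$. Let $\Pi$ be the orthogonal projection onto the orthogonal complement of the span of all $\ker A(\xi)$, $\xi\ne0$. It defines a null form for $A$ and $B=0$. Since $(n-1)\beta<1$, Proposition \ref{div} gives, for every $1<p<\infty$,
\begin{equation}\label{Pi}
\|\Pi w\|_{L^p}\le\eps\|w\|_{L^p}+C_\eps\|a(D)w\|_{L^p}.
\end{equation}

\begin{proof}[Necessity of \eqref{T}]
We recall Tartar's argument. We may assume that $\xi_1,\dots,\xi_s$ is a minimal dependent set and, after rescaling, that $\sum\xi_i=0$. The solutions $u^j=c+\sum_it_i\lambda_i\cos(j\xi_i\cdot x)$ converge weakly to $c$, so the mean value of $F(u^1)$ must equal $F(c)$. The coefficient of $t_1\cdots t_s$ in this mean value is a positive multiple of $\FF(\lambda_1,\dots,\lambda_s,c,\dots,c)$. Polarization in $c$ gives \eqref{T}.
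\end{proof}

\begin{proof}[Sufficiency of \eqref{T}]
Let $u^j\wto_Au$ in $L^r_{loc}$, and put $w^j=\phi_0(u^j-u)$ for a test function $\phi_0$. The difference $F(u+w^j)-F(u)$ is a finite sum of terms $c(u)\FF_s(w^j,\dots,w^j)$. Here $s\ge1$, $c$ is a monomial of degree $r-s$, and the $s$-linear form $\FF_s$ is obtained by freezing $r-s$ arguments of $\FF$. Since $\FF_s(w^j,\dots,w^j)$ is bounded in $L^{r/s}$, it suffices to show that it tends to zero in $\mathcal D'$.

For $s=1$ this is clear, and for $s=2$ it follows from Theorem \ref{ThmA} with $p=2$. For $s=n=3$, apply \eqref{tri} to $(\phi w^j,w^j,w^j)$, with $\phi$ a test function, and use Lemma \ref{loc}. For $s>n$, any $s$ frequencies are dependent, so $\FF_s$ vanishes on $(\ker\Pi)^s$. The claim then follows because $\Pi w^j\to0$ in $L^r$, by \eqref{Pi} and Lemma \ref{loc}.
\end{proof}

\begin{proof}[$\HH$ regularity]
Let $F$ satisfy \eqref{T}, and let $u\in L^r_A$ have norm one. If $r=2$, use Theorem \ref{ThmA}. If $r>n$, then $\Pi u=0$ by \eqref{Pi}, so $F(u)=0$.

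Let $r=n=3$, and expand $F(u)$ into terms $\FF(\Delta_{k_1}u,\Delta_{k_2}u,\Delta_{k_3}u)$. The terms in which one index exceeds both others by at least $5$ add up to $3\sum_k\FF(\Delta_ku,\Delta_{\le k-5}u,\Delta_{\le k-5}u)$, which is bounded in $\HH$ by \eqref{LP}. The remaining terms form finitely many sums $\sum_kh_k$, where
\[h_k=\FF(\Delta_ku,\Delta_{k-c}u,\Delta_{\le k-c'}u),\qquad0\le c\le c'\le5.\]
Define $I_i$ and $g_k$ as in \S\ref{positive}. For every smooth $T(\omega)$, the definition of $\|T\|_*$ and H\"older's inequality in $L^3(\ell^2)\times L^3(\ell^2)\times L^3(\ell^\infty)$ give
\[\sum_k|\Lambda_T(w_k,\Delta_{k-c}u,\Delta_{\le k-c'}u)|\lesssim\|T\|_*\|(w_k)\|_{L^3(\ell^2)}.\]
Apply \eqref{tri} to $(g_k\Delta_ku,\Delta_{k-c}u,\Delta_{\le k-c'}u)$. The last two terms vanish, and $a(D)(g_k\Delta_ku)$ is controlled by \eqref{comm} with $X=a$. Hence $I_i\lesssim\eps+2^{-i}\eps^{-N}$, and we conclude as before.
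\end{proof}

\section{Proof of Theorem \ref{ThmC}}\label{S6}
In this section $A$ is the system \eqref{sys}. We write $\zeta=(\tau,\xi)\in\R^{10}$ for the frequency dual to $(t,x)$ and $\eta\in\R^3$ for the frequency dual to $y$. We put $P(\zeta)=(\tau^2-|\xi|^2)/|\zeta|^2$.

\subsection{Weak continuity}
The equations for $w^i$ and $z^i$ prevent $v^1$ and $v^2$ from oscillating or concentrating at frequencies near $\eta=0$. This rests on the following endpoint estimate.

\begin{lemma}\label{endpoint}
For every $\eps>0$ there is a symbol $\mu$ on $\R^{10}$ with $\|P-\mu P^2\|_{M_3}\le\eps$.
\end{lemma}

\begin{proof}
The rescaling in the proof of Lemma \ref{charts} covers the light cone by the boxes $\BB_{1/2}$ of finitely many charts with $l=1$ and $k=\rho=8$. Let $q_\nu$ be their normal variables. Let $\psi_\nu$ be symbols supported in these boxes with $\sum\psi_\nu=1$ on the cone, and put
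\[h_L=\sum_\nu\psi_\nu\,\frac1L\sum_{i=1}^L\chi(2^iq_\nu).\]
Each $P\psi_\nu$ is a smooth multiple of $\vartheta q_\nu$, so $\|Ph_L\|_{M_3}\lesssim L^{-1/6}$ by Lemma \ref{cut}(iv). The symbol $1-h_L$ vanishes on the cone and therefore equals $\mu P$ for a symbol $\mu$. Thus $P-\mu P^2=Ph_L$, and we take $L$ large.
\end{proof}

Let $u_j\wto_Au$ in $L^3_{loc}$, and let $\phi_0$ be a test function. Fix $i\in\{1,2\}$, and denote by $v_j,w_j,z_j$ the components of $\phi_0(u_j-u)$ with upper index $i$. For brevity we write $mv$ for $m(D)v$.

Let $h=\vartheta_0(|\eta|/(\delta|\zeta|))$, where $\vartheta_0\in C_c^\infty(\R)$ equals $1$ near $0$. This is a symbol on $\R^{13}$. Rescaling $\eta$ shows that $\|h\|_{M_3}\lesssim1$ and $\|h\tau\eta_1|\zeta|^{-2}\|_{M_3}\lesssim\delta$. By \eqref{sys} and Lemma \ref{loc},
\[h(v_j-Pw_j)\to0\quad\text{and}\quad h(Pv_j-\tau\eta_1|\zeta|^{-2}z_j)\to0\quad\text{in }L^3.\]
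Symbols in $\zeta$ alone act boundedly on $L^3(\R^{13})$, by Fubini's theorem. With $\mu$ from Lemma \ref{endpoint}, it follows that
\[hv_j=h(P-\mu P^2)w_j+\mu h\tau\eta_1|\zeta|^{-2}z_j+o(1).\]
Choosing $\delta$ small, depending on $\mu$, we get $\limsup_j\|hv_j\|_{L^3}\lesssim\eps$.

Define a $1$-form $\theta^i_j$ on $\R^{13}$ by
\[\widehat{\theta^i_j}=(1-h)\,\frac{\eta\cdot\hat v_j}{|\eta|^2}\,(\zeta,\eta).\]
It is closed and tends weakly to zero in $L^3$. By Lemma \ref{loc}, applied to the operator $\curl_y$, its $y$-component $\theta^i_{j,y}$ differs from $(1-h)v_j$ by $o(1)$ in $L^3$. Returning to the original components of $u_j$, we have shown that on any open set where $\phi_0=1$,
\[\limsup_j\|v^i_j-v^i-\theta^i_{j,y}\|_{L^3}\lesssim\eps\qquad(i=1,2).\]

We now use the theorem of J. Robbin, R. Rogers, and B. Temple \cite[Theorem 1.1]{RRT87}: if three differential forms converge weakly in $L^3$ and their exterior derivatives are precompact in $W^{-1,3}_{loc}$, then their wedge product converges in $\mathcal D'$ to the product of the limits. It applies to
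\[v^1\cdot dy+\theta_j^1,\qquad v^2\cdot dy+\theta^2_j,\qquad(v^3_j\cdot dy)\wedge dt\wedge dx_1\wedge\dots\wedge dx_9,\]
because the exterior derivative of the last form involves only $\curl_yv_j^3$. We obtain
\[\det(v^1+\theta^1_{j,y},\,v^2+\theta^2_{j,y},\,v^3_j)\to F(u)\quad\text{in }\mathcal D'.\]
For large $j$ the left side differs from $F(u_j)$ by $O(\eps)$ in $L^1$. As $\eps$ is arbitrary, $F$ is weakly continuous.

\subsection{Failure of higher integrability}
Write $X=(t,x)\in\R^{10}$ and $\ell(X)=\log^+(1/|X|)$. Let $\mathcal X$ be the Banach space of triples $(V,W,Z)\in L^3(\R^{10})^3$ that are supported in $\{|X|\le2\}$ and satisfy
\[\Delta_{t,x}V=\Box W,\qquad\Box V=\partial_tZ.\]
We claim that $V\ell^{1/2}\notin L^3$ for some element of $\mathcal X$.

Let $\Phi=t\Phi_0$, with $\Phi_0$ as in \S\ref{sharp} for $d=9$. Then $\Box^2\Phi=0$. By \eqref{disp} we have $\|\partial^\gamma\Phi(t,\cdot)\|_{L^3}^3\lesssim(1+|t|)^{-1}$, so
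\[\|\partial^\gamma\Phi\|_{L^3(|X|\le2R)}\lesssim(\log R)^{1/3}\qquad(R\ge2).\]
Take $\psi\in C_c^\infty(\{|X|<2\})$ equal to $1$ for $|X|\le1$, and set
\[\Psi=R^{1/3}\psi(X)\Phi(RX),\qquad(V,W,Z)=(\Box\partial_t\Psi,\ \Delta_{t,x}\partial_t\Psi,\ \Box^2\Psi)\in\mathcal X.\]
Since $\Box^2\Phi=0$, at most three derivatives fall on $\Phi(RX)$ in each component. Hence $\|(V,W,Z)\|_{L^3}\lesssim(\log R)^{1/3}$. On the other hand, $V(X)=2R^{10/3}(\partial_t^2\Phi_0)(RX)$ for $|X|\le1$, and $\partial_t^2\Phi_0$ is a nonzero analytic function. Integrating over $|X|\le1/R$ gives $\|V\ell^{1/2}\|_{L^3}\gtrsim(\log R)^{1/2}$. Letting $R\to\infty$, the closed graph theorem proves the claim.

Fix such a triple. Since $V^2\ell\notin L^{3/2}$, there is $\Gamma\ge0$ in $L^3$, supported in $\{|X|\le1\}$, with $\int V^2\Gamma\ell=\infty$. Choose $c^1,c^2,c^3\in C_c^\infty(\R^3)$ equal to $y_1^2/2$, $y_1y_2$ and $y_3$, respectively, for $|y|\le3$. Define
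\[v^i=V\,\nabla\partial_1c^i,\quad w^i=W\,\nabla\partial_1c^i,\quad z^i=Z\,\nabla c^i\quad(i=1,2),\qquad v^3=\Gamma\,\nabla c^3.\]
This is a compactly supported solution of \eqref{sys} in $L^3$, and $F(u)=V^2\Gamma\ge0$ for $|y|\le3$. Young's inequality gives $F(u)\ell\le F(u)\log(2+F(u))+e^\ell$ there. The function $e^\ell$ is integrable over $B(0,2)$, whereas $F(u)\ell$ is not. This completes the proof of Theorem \ref{ThmC}. \qed

\section{Open problems related to Question \ref{Q}}\label{S7}

\subsection{The remaining dimensions}
Tartar's condition \eqref{T} implies weak continuity for all systems when $n\le3$, and it does not when $n\ge5$. When $n=4$, Theorem \ref{ThmA} covers all bilinear quantities, but we have not settled the cubic and quartic cases. We also do not know the least dimension in which a weakly continuous polynomial can fail to be $\HH$ regular. By Theorems \ref{ThmB} and \ref{ThmC}, it lies between $4$ and $13$.

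\subsection{Bounded sequences}
The loss of weak continuity in \S\ref{sharp} is caused by concentration at the natural exponent. It leaves open whether \eqref{T} implies $F(u^j)\to F(u)$, for an arbitrary system in dimension $n\ge4$, when the sequence $u^j\wto_Au$ is also bounded in $L^\infty$.

\end{document}
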